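\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\tM}{\widetilde{M}}

\title[Sup-norm savings independent of the degree]{Sup-norm savings independent of the degree for division algebras over function fields}
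\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a central division algebra of degree $n$ over $\FF_q(T)$, where the characteristic exceeds $n$ and $q$ is large in terms of $n$. We bound the sup-norm of tempered Hecke eigenforms attached to an arbitrary order in $A$ by a negative power of the covolume, uniformly in the algebra and the order. As $q\to\infty$ the saving in the exponent tends to $1/24$ for every $n$, and to $1/8$ for prime $n$. The savings known over $\mathbb{Q}$ tend to zero as $n$ grows. The proof bounds the value of a form at a point in terms of the dimension of a cone of nilpotent Higgs fields, and estimates this dimension by additive combinatorics in $A$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and earlier work}

An order in a central division algebra of degree $n$ over a global field determines a compact arithmetic quotient, say of volume $V$. An $L^2$-normalised Hecke eigenform $\phi$ on it, with bounded archimedean parameters, satisfies the baseline bound $\|\phi\|_\infty\ll1$. A function of constant modulus has sup-norm $V^{-1/2}$. The sup-norm problem in the volume aspect asks for a bound $\|\phi\|_\infty\ll V^{-\delta+\varepsilon}$ with $\delta$ as close to $1/2$ as possible.

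Over $\mathbb{Q}$, the main tool is the amplification method of Iwaniec and Sarnak \cite{IS}. For a fixed quaternion algebra it gives $\delta=1/24$, as shown by Templier \cite{Te} for Eichler orders and by Saha \cite{Sah} for all orders. Khayutin, Nelson and Steiner \cite{KNS} used theta functions to reach $\delta=1/4$ for Eichler orders of squarefree level, uniformly in the algebra.

In higher degree, Toma \cite{To1} proved hybrid bounds with $\delta=(8n^3(n-1))^{-1}$ for odd primes $n$, uniformly in the algebra and the order. In composite degree he treats certain Eichler-type orders in a fixed algebra of odd degree. He asks for an argument that covers arbitrary orders and the full discriminant. Related results in higher rank include \cite{BM,Mar} in the spectral aspect and \cite{To2} in the level aspect.

The decay of $\delta$ with $n$ reflects a limitation of the method. Heuristically, an amplifier of length $L$ saves a factor $L$ in $|\phi|^2$. The order has about $L^{2(n-1)}/V$ relevant elements of a given norm near $L^2$, and each has weight $L^{1-n}$. Even perfect upper bounds for the counting problem thus restrict us to $L\le V^{1/n}$ and $\delta\le1/2n$. So it is natural to ask whether a saving independent of $n$ holds for all orders. To our knowledge this has been open over every global field, even for maximal orders.

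Over function fields, Sawin \cite{Saw} proposed a geometric approach. He observed that the stalks of a perverse sheaf with nilpotent singular support are controlled by the nilpotent Higgs fields at the point in question. For newforms of squarefree level on $\GL_2$ over $\FF_q(T)$ he obtained, through the Whittaker expansion, a saving that tends to $1/4$ as $q\to\infty$.

\subsection{The main results and methods}

We answer both questions above over $F=\FF_q(T)$ for large $q$. Throughout, $n\geq2$ and \emph{the characteristic is larger than $n$}. Let $A$ be a central division algebra of degree $n$ over $F$, and let $X=\mathbb{P}^1$. An \emph{order} $\cO$ is a coherent sheaf of $\cO_X$-subalgebras of $A$ with generic fibre $A$. Automorphic forms for $\cO$ are functions on the finite set
\[
Y=A^\times\backslash A_{\mathbb{A}}^\times/\mathbb{A}^\times\widehat{\cO}^\times .
\]
A point $x\in Y$ is a locally free right $\cO$-module $E$ of rank one, up to twists by $\cO_X(1)$. We give it the mass $1/|\Aut E|$ and let $V$ be the total mass. The baseline bound is then $\|\phi\|_\infty\le q^{n/2}\|\phi\|_2$. A \emph{Hecke eigenform} is an eigenfunction of the Hecke algebras at all places where $\cO$ is a matrix algebra. It is \emph{tempered} if its Satake parameters are unitary or, equivalently, if its Jacquet--Langlands transfer is cuspidal.

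\begin{theorem}\label{thm-all}
For every $n$ there is a constant $c_n$ with the following property. Let $\cO$ be any order in any central division algebra of degree $n$ over $\FF_q(T)$. If $\phi$ is an $L^2$-normalised tempered Hecke eigenform for $\cO$, then
\[
\|\phi\|_\infty\ll_{n,q}V^{-\frac1{24}+\frac{c_n}{\log q}}.
\]
\end{theorem}

In prime degree the saving is larger, and no hypothesis on the eigenform is needed.

\begin{theorem}\label{thm-prime}
If $n$ is prime, then every $L^2$-normalised Hecke eigenform for any order $\cO$ satisfies
\[
\|\phi\|_\infty\ll_{n,q}V^{-\frac18+\frac{c_n}{\log q}}.
\]
\end{theorem}

For $n\geq5$ and large $q$, Theorem \ref{thm-prime} passes the heuristic limit $1/2n$ of amplification. No saving larger than $\frac14+\frac1{4(n+1)}$ can hold for all orders (see Section \ref{sec-remarks}). Both theorems therefore give the best uniform saving up to an absolute constant factor.

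They follow from a pointwise bound. For $x=E$, let $\cO_x=\mathcal{E}nd_{\cO}(E)$. This is an order locally isomorphic to $\cO$. Let $\cO_x^\vee\subset A$ be its dual under the reduced trace, and put
\[
d=-\deg\cO=-\deg\cO_x,\qquad
\nu(x)=\dim\{\xi\in H^0(X,\cO_x^\vee\otimes\omega_X)\otimes\overline{\FF}_q:\xi^n=0\}.
\]
The discriminant of $\cO$ has norm $q^{2d}$, and $V=q^{d(1+o(1))}$.

\begin{theorem}\label{thm-point}
There is a constant $C_n$, depending only on $n$, such that every $L^2$-normalised tempered Hecke eigenform satisfies
\[
|\phi(x)|^2\le C_n^{\,d}\,q^{\nu(x)-d+n^2}\qquad(x\in Y).
\]
\end{theorem}

The proof has three parts. The first (Section \ref{sec-amp}) reduces Theorem \ref{thm-point} to the limit in which $\cO$ is fixed and the constant field grows. We regard the amplified pretrace formula as a matrix. The traces of its powers count points on varieties defined by equations of bounded degree, so Bombieri's bound \cite{Bo} limits the number of Frobenius eigenvalues involved. A tensor power argument then turns an unspecified constant in the limit into $C_n^d$. This replaces the computation of characteristic cycles and polar multiplicities in \cite{Saw}.

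The second part (Section \ref{sec-limit}) treats this limit. We show that an eigenform is, up to a negligible error, a combination of trace functions of perverse sheaves with nilpotent singular support. Sawin's observation then applies. Several known ideas enter here. Lafforgue's theorem is used to prove statements about sheaves, as in the appendix of \cite{FGV}. Hecke functors become exact after passing to a Whittaker-type category, as in \cite{Ga}. The proof of nilpotence, a property predicted by Laumon \cite{Lau}, adapts the argument of \cite[\S20]{AGKRRV} for the unramified case.

The third part (Section \ref{sec-count}) is the counting problem, which now consists in bounding $\nu(x)$. A degeneration shows that $\nu(x)$ is at most the sum of the largest $n(n-1)/2$ successive minima of $\cO_x$. Products of subspaces of a division algebra grow, so the successive minima cannot be too unbalanced. The only subalgebras that need separate treatment are those of index two, which is why composite degrees are accessible.

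\subsection*{Notation}
For a place $y$ we write $\fo_y$ for the completed local ring and $\varpi_y$ for a uniformiser. When the constant field is $\FF_Q$, we put $Q_y=Q^{\deg y}$. Finite places are identified with monic irreducible polynomials. The function $\delta_x$ is defined by $\langle f,\delta_x\rangle=f(x)$. Constructible sheaves have coefficients in $\overline{\mathbb{Q}}_\ell\cong\mathbb{C}$, and \emph{geometrically} means over $\overline{\FF}_q$. For subspaces $W,W'$ of $A$, the span of all products is denoted by $WW'$.

\section{Division algebras and their arithmetic quotients}\label{sec-setup}

Let $S$ be the set of places with $\cO_y\not\cong M_n(\fo_y)$, and let $2d_y$ be the length of $\cO_y^\vee/\cO_y$. Then $d=\sum_y d_y\deg y$ and $d_y\geq1$ for $y\in S$. Moreover, $\cO_y$ contains $\varpi_y^{d_y}$ times a maximal order.

Fix a place $v$ of degree $d+1$, so that $v\notin S\cup\{\infty\}$. Put
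\[
X^\circ=X\setminus(S\cup\{v,\infty\}),\qquad k_0=n\deg v .
\]
We call $Q=q^k$ \emph{admissible} if $k\equiv1\pmod{k_0}$. Over such a constant field, $A$ remains a division algebra and $v$ remains a place. Let $Y_Q$ be the corresponding double coset space. Every $x\in Y$ gives a point of $Y_Q$. The endomorphisms of a point of $Y_Q$ form a finite field of degree at most $n$ over $\FF_Q$, so $\|\delta_x\|^2=|\Aut x|\le Q^n$.

\subsection{The volume}
The Tamagawa number of $A^\times$ is one \cite{We}, which gives
\[
V\asymp_n q^{d-n^2}\prod_{y\in S}(1-q_y^{-1})\frac{\vol(\cO_y)}{\vol(\cO_y^\times)}.
\]
Reducing modulo the radical shows that $\vol(\cO_y^\times)/\vol(\cO_y)$ lies between $(1-q_y^{-1})^n$ and $1$. Since $\deg S\le d$, we obtain for fixed $n$ and $q$
\begin{equation}\label{eq-vol}
V=q^{d(1+o(1))}\qquad(d\to\infty).
\end{equation}

\subsection{The spectrum}\label{sec-spectrum}
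Let $Q$ be admissible. Every automorphic representation of $A^\times_{\mathbb{A}}$ transfers to a discrete automorphic representation of $\GL_n$, compatibly with the local correspondences \cite[\S3.4]{BR}. If the transfer is not cuspidal, then at each $y\notin S$ two of its Satake parameters have ratio $Q_y$ \cite{MW}. If it is cuspidal, then by \cite{Laf} its Satake parameters are the Frobenius eigenvalues of an irreducible lisse sheaf $\sigma$ of rank $n$ on $X\setminus S$, pure of weight zero. The local correspondences preserve depth \cite{ABPS}. So if the representation occurs in $L^2(Y_Q)$, the Swan conductors of $\sigma$ at the geometric points of $S$ sum to $O_n(d)$.

Let $\tau,\rho$ be lisse sheaves of rank at most $n$ on $X^\circ$ over any extension $\FF_Q$, pure of weight zero, with Swan conductors bounded in this way. Let $\Omega(\tau,\rho)$ be the multiset of Frobenius eigenvalues on the space of geometric homomorphisms $\rho\to\tau$. Its elements have modulus one. Deligne's theorem \cite{De} gives
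\begin{equation}\label{eq-RH}
\sum_{y\in X^\circ,\ \deg y=j}\tr\tau(y)\,\overline{\tr\rho(y)}=\frac{Q^j}{j}\sum_{z\in\Omega(\tau,\rho)}z^j+O_n(dQ^{j/2}).
\end{equation}
An irreducible $\sigma$ is geometrically a sum of $r$ distinct irreducible sheaves $\sigma_1,\dots,\sigma_r$, permuted cyclically by Frobenius, where $r\mid n$. In particular it stays irreducible over extensions of degree prime to $n$. If $\tau$ is also irreducible, then $\Omega(\tau,\sigma)$ is empty unless $\tau\cong\sigma\otimes\zeta^{\deg}$ for some $\zeta$. In that case $\Omega(\tau,\sigma)=\zeta\mu_r$, and we write $\tau\sim\sigma$.

Let $w_\sigma(x)=\sum_j|\phi_j(x)|^2$, where $(\phi_j)$ is an orthonormal basis for the span of the eigenforms on $Y_Q$ with parameter $\sim\sigma$. Sums over $\sigma$ will run over representatives of the classes that occur. Thus
\begin{equation}\label{eq-mass}
\sum_\sigma w_\sigma(x)\le\|\delta_x\|^2\le Q^n .
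\end{equation}

\section{The amplified pretrace formula}\label{sec-amp}

We remove the non-tempered spectrum by an operator at $v$, in the spirit of \cite{LV}. Let $\sU$ be the element of the spherical Hecke algebra at $v$ with Satake transform
\[
u(\alpha)=\prod_{i\ne j}(1-Q_v^{-1}\alpha_i/\alpha_j).
\]
It annihilates non-tempered forms. Its eigenvalue $u(\sigma)$ on a tempered form lies in $[2^{-n^2},2^{n^2}]$. By Macdonald's formula,
\begin{equation}\label{eq-U}
\sU=\sum_\lambda c_\lambda(Q_v)\,T_{\le\lambda}.
\end{equation}
Here $\lambda$ runs over the dominant coweights below $(n-1,n-3,\dots,1-n)$, the operator $T_{\le\lambda}$ is the sum of the double cosets of type at most $\lambda$, and $c_\lambda$ is a Laurent polynomial with integer coefficients depending only on $n$ and $\lambda$.

For a monic polynomial $l$ prime to $S\cup\{v\}$, let $\lambda_\sigma(l)$ be the corresponding Dirichlet coefficient of $L(s,\sigma)$. Suppose that $n\mid\deg l$. Let $N_\lambda(l)$ be the number of sections $\gamma$ of $\cO_x(b\infty)$ over $\FF_Q$, where $b=\deg(l)/n+(n-1)\deg v$, such that
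\[
\nr\gamma\in\FF_Q^\times\, l\,v^{n(n-1)},\qquad v^{1-n}\gamma\text{ has type at most $\lambda$ at $v$}.
\]
The pretrace formula for the product of $\sU$ and the $l$-th Hecke operator reads
\begin{equation}\label{eq-pretrace}
G(l):=\sum_\sigma u(\sigma)w_\sigma(x)\lambda_\sigma(l)=Q^{-\frac{n-1}{2}\deg l}\sum_\lambda c_\lambda(Q_v)N_\lambda(l).
\end{equation}

\begin{lemma}\label{lem-power}
Let $a_k=\sum_{i=1}^B\pm\alpha_i^k$. If $a_k=O(R^k)$ as $k\to\infty$ in a progression $k\equiv1\pmod{k_1}$, then $|a_1|\le BR$.
\end{lemma}

\begin{proof}
Group the terms of $a_{1+k_1t}$ according to $\beta=\alpha_i^{k_1}$. The coefficient of $\beta^t$ must vanish when $|\beta|>R^{k_1}$. Now put $t=0$.
\end{proof}

\begin{proposition}\label{prop-transfer}
Fix $\cO$, $x\in Y$ and $\theta\geq-d$. Suppose that $w_\sigma(x)\ll Q^\theta$ for all admissible $Q$ and all $\sigma$ over $\FF_Q$, with a constant independent of $Q$ and $\sigma$. Then over $\FF_q$ we have $w_\sigma(x)\le C_n^dq^\theta$.
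\end{proposition}

\begin{proof}
Choose a multiple $m\asymp_n d$ of $2n$ that is at least $2(n+d)$ and large in terms of $n$. Let $\mathbf{G}_Q$ be the real matrix $(G(ll'))$, where $l,l'$ run over the monic polynomials over $\FF_Q$ of degrees $m,2m$ prime to $S\cup\{v\}$. For $s\geq1$ put
\[
\mathcal{M}_s(Q)=\tr(\mathbf{G}_Q\mathbf{G}_Q^t)^s=\sum_{l_1,\dots,l_{2s}}\ \prod_{i\bmod 2s}G(l_il_{i+1}),
\]
where $\deg l_i$ is alternately $m$ and $2m$.

We first bound $\mathcal{M}_s(Q)$ using the spectral side of \eqref{eq-pretrace}. Constants may depend on everything except $Q$ and the parameters. For parameters $\tau_1,\dots,\tau_{2s}$, the sum of $\prod_i\lambda_{\tau_i}(l_il_{i+1})$ over the $l_i$ is a coefficient of an Euler product in variables $z_1,\dots,z_{2s}$. The factor at $y$ is
\[
1+\sum_i\tr\tau_{i-1}(y)\tr\tau_i(y)\,z_i^{\deg y}+(\text{terms of order at least $2$ in the $z_i^{\deg y}$}),
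\]
and each of its coefficients is bounded. Take logarithms. The terms of order at least $2$ contribute $O(Q^{j/2})$ in total degree $j$. By \eqref{eq-RH}, the linear terms contribute $O(Q^j)$ to the coefficient of $z_i^j$, and only $O(Q^{j/2})$ unless $\tau_{i-1}\sim\tau_i^\vee$. Exponentiating, we obtain
\[
\mathcal{M}_s(Q)\ll Q^{3ms}\sum_{\tau_1,\dots,\tau_{2s}}\prod_iw_{\tau_i}(x)\bigl(\mathbf{1}_{\tau_{i-1}\sim\tau_i^\vee}+Q^{-m/2}\bigr).
\]
Expand the product. Each factor $Q^{-m/2}\le Q^{\theta-n}$ cuts the cycle of indices, and in each remaining chain one parameter determines the others. By \eqref{eq-mass} and the hypothesis, a chain of length $t$ contributes $O(Q^{n+(t-1)\theta})$. There are as many cuts as chains, unless there is no cut at all. Hence
\begin{equation}\label{eq-moment}
\mathcal{M}_s(Q)\ll Q^{3ms+2s\theta+n+d}.
\end{equation}

Next we use the geometric side. It expresses $\mathcal{M}_s(Q)$ through the numbers of $\FF_Q$-points of $O_n(1)^s$ affine varieties over $\FF_q$. The coordinates are the coefficients of the $l_i$ and of the sections $\gamma_i$, the scalars in the norm conditions and their inverses, and the inverses of the $l_i$ modulo the finite places in $S\cup\{v\}$. The condition at $v$ says that the minors of $\gamma_i$ are divisible by prescribed powers of $v$. So there are $O_n(sm)$ variables and $O_n(sm)$ equations, all of degree at most $n+1$.

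For an affine variety given by $R$ equations of degree at most $e$ in $N$ variables, the zeta function has at most $(4e+9)^{N+R}$ zeros and poles \cite{Bo} (see also \cite[Theorem 12]{Ka1}). Thus, for $k\equiv1\pmod{k_0}$, the number $\mathcal{M}_s(q^k)$ is a sum of at most $C^{2sm}$ terms $\pm\alpha^k$, where $C$ depends only on $n$. Lemma \ref{lem-power} and \eqref{eq-moment} give
\[
\|\mathbf{G}_q\|^{2s}\le\mathcal{M}_s(q)\le C^{2sm}q^{3ms+2s\theta+n+d}.
\]
Letting $s\to\infty$, we find that $\|\mathbf{G}_q\|\le C^mq^{3m/2+\theta}$.

Finally we amplify. Test $\mathbf{G}_q$ against the vectors $(\overline{\lambda_\sigma(l)})$ and $(\overline{\lambda_\sigma(l')})$, supported on primes. By \eqref{eq-RH}, their squared norms are $\asymp_nq^m/m$ and $\asymp_nq^{2m}/m$. By \eqref{eq-RH} and \eqref{eq-mass}, the parameters $\tau\not\sim\sigma$ contribute $O_n(d^2q^{n+3m/2})$ in total. Therefore
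\[
w_\sigma(x)\ll_n mq^{-3m/2}\|\mathbf{G}_q\|+m^4q^{n-3m/2}\ll_n m^4C^mq^\theta.\qedhere
\]
\end{proof}

\section{Counting nilpotent elements}\label{sec-count}

In this section we write $\cO$ for $\cO_x$ and $\nu$ for $\nu(x)$. As a vector bundle,
\[
\cO=\bigoplus_{i=1}^{n^2}\cO_X(-e_i\infty)\,b_i,\qquad e_1\le\dots\le e_{n^2},\qquad\sum_ie_i=d .
\]
A section of $\cO(-\infty)$ has reduced norm zero and so vanishes. Hence $e_i\geq0$, and we may take $b_1=1$. The $e_i$ are the successive minima of $\cO$: the global sections of $\cO(t\infty)$ span the same $F$-space as the $b_i$ with $e_i\le t$. Put $i_1=n(n+1)/2$.

\subsection{Reduction to successive minima}
All dimensions of cones are taken over $\overline{\FF}_q$. The first lemma is a standard estimate for the global nilpotent cone on $\mathbb{P}^1$.

\begin{lemma}\label{lem-poly}
Let $e\geq0$. The nilpotent $s\times s$ matrices whose entries are polynomials of degree at most $e$ form a cone of dimension at most $\binom s2(e+2)$.
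\end{lemma}

\begin{proof}
The kernels of the powers of such a matrix $\xi$ form a flag of subbundles of $\cO_X^s$ of bounded degrees. Let $\mathfrak p\subset\mathfrak g=\mathcal{E}nd(\cO_X^s)$ be its stabiliser and $\mathfrak n\cong(\mathfrak g/\mathfrak p)^\vee$ the nilradical. Consider the scheme of pairs consisting of a flag with the same ranks and degrees and a section of its $\mathfrak n(e)$. It suffices to bound the dimension of its tangent space at the pair defined by $\xi$. This space is $H^0(\mathcal T)$, for an extension
\[
0\to\mathfrak n(e)\to\mathcal T\to\mathfrak g/\mathfrak p\to0 .
\]
Conjugation gives a map $\mathfrak g\to\mathcal T$. At the generic point of $X$, the centraliser of $\xi$ lies in $\mathfrak p$ and has dimension $\dim\mathfrak p-\dim\mathfrak n$. So $[\mathfrak p,\xi]=\mathfrak n$ there, and the map is generically surjective. As $\mathfrak g$ is trivial, $H^1(\mathcal T)=0$. Hence $h^0(\mathcal T)=\chi(\mathcal T)=(e+2)\operatorname{rank}\mathfrak n$.
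\end{proof}

By Tsen's theorem we may identify $A\otimes\overline{\FF}_q$ with $M_n(\overline{\FF}_q(T))$.

\begin{lemma}\label{lem-freeze}
Let $\xi_i(T)$ be finitely many matrices that are regular at $T=t$, and let $a_i$ be integers. In the space of tuples of polynomials $(x_i)$ with $\deg x_i\le a_i$, the cone on which $\sum x_i(T)\xi_i(T)$ is nilpotent has dimension at most that of the cone on which $\sum x_i(T)\xi_i(t)$ is nilpotent.
\end{lemma}

\begin{proof}
We may assume $t=0$. The nilpotence of $\sum x_i(T)\xi_i(zT)$ is a closed condition on $(z,(x_i))$, as one sees by expanding in powers of $T$. It defines a family of cones over the $z$-line. The members with $z\ne0$ are all isomorphic, and the dimension of a cone is upper semicontinuous.
\end{proof}

\begin{proposition}\label{prop-top}
We have $\nu\le\sum_{i>i_1}e_i$.
\end{proposition}

\begin{proof}
Let $(\xi_i)$ be the basis dual to $(b_i)$. The sections of $\cO^\vee\otimes\omega_X$ are the sums $\sum x_i\xi_i\,dT$ with $\deg x_i\le e_i-2$. If $e_{i_1}\le1$, the whole space has dimension at most $\sum_{i>i_1}e_i$. Otherwise apply Lemma \ref{lem-freeze} at a point $t$ where the $\xi_i(t)$ are linearly independent. The conditions $\deg x_i\le e_{i_1}-2$ define a linear subspace of codimension $\sum_{i>i_1}(e_i-e_{i_1})$. By Lemma \ref{lem-poly}, the cone meets this subspace in dimension at most $(n^2-i_1)e_{i_1}$. Adding the two numbers gives the claim.
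\end{proof}

\subsection{Products of subspaces}
If $W$ is a subspace of a division algebra $H$ of finite dimension over $F$, then
\begin{equation}\label{eq-half}
\dim W>\tfrac12\dim H\quad\Longrightarrow\quad W^2=H .
\end{equation}
Indeed, a non-zero linear form $\kappa$ vanishing on $W^2$ would make $W$ isotropic for the non-degenerate form $\kappa(ab)$. For smaller subspaces we use the following linear version of Olson's theorem (compare \cite{EL}). The proof is Hamidoune's method of atoms \cite{Ha}.

\begin{lemma}\label{lem-olson}
Let $W\ni1$ and $W'\ne0$ be subspaces of $A$ with $W'W\ne A$. Then $\dim W'W-\dim W'$ is at least $\frac12\dim W$ if $W$ generates $A$, and at least $\dim W-n$ if $n$ is prime.
\end{lemma}

\begin{proof}
Let $\kappa$ be the minimum of $\dim ZW-\dim Z$ over subspaces $Z\ne0$ with $ZW\ne A$. The space $Z^*=(ZW)^\perp$ is non-zero and satisfies $WZ^*\subset Z^\perp$, so
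\[
\dim WZ^*-\dim Z^*\le\dim ZW-\dim Z.
\]
By symmetry, the problem with $W$ on the left has the same minimum, and $Z^*$ is a minimiser for it whenever $Z$ is a minimiser.

Let $H$ have the least dimension among the minimisers of both problems. By symmetry we may assume that $\dim HW=\dim H+\kappa<n^2$, and after a translation that $1\in H$. For $0\ne h\in H$, the space $H'=h^{-1}H$ is another minimiser containing $1$, and
\[
\dim(H+H')W+\dim(H\cap H')W\le\dim(H+H')+\dim(H\cap H')+2\kappa .
\]
In particular $\dim(H+H')W<2\dim H+\kappa\le\dim HW+\dim H^*=n^2$. Thus both $H+H'$ and $H\cap H'$ compete for the minimum, and both attain it. So $H'=H$, which shows that $H$ is a proper subalgebra.

Now $\kappa=\dim HW-\dim H$. If $n$ is prime, then $\dim H\le n$. If $W$ generates $A$, then $HW$ is an $H$-vector space larger than $H$, so $\kappa\geq\frac12\dim HW$.
\end{proof}

\begin{proposition}\label{prop-nu}
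We have $\nu\le\frac{11}{12}d$. If $n$ is prime, then $\nu\le\frac34d$.
\end{proposition}

\begin{proof}
Put $\beta=\sum_{i\le i_1}e_i$, so that $\nu\le d-\beta$ by Proposition \ref{prop-top}. Let $W_i$ be the span of $b_1,\dots,b_i$. If $\dim W_i^t\geq j$, then $e_j\le te_i$.

Suppose that $n$ is prime. Lemma \ref{lem-olson} gives $e_j\le2e_i$ for $i=\lceil(j+n)/2\rceil\le i_1$. Each $i$ arises from at most two values of $j$, so $d\le4\beta$.

For general $n$, put $i_0=\lfloor n^2/3\rfloor+1$, $W=W_{i_0}$ and $a=e_{i_0}$. Then $\beta\geq an^2/6$. Suppose first that $W$ generates $A$. Lemma \ref{lem-olson} gives $\dim W^2>n^2/2$ and $\dim W^3>2n^2/3$, and then $W^4=A$ by \eqref{eq-half}. So all $e_j$ are at most $4a$, and at most $n^2/3$ of them exceed $3a$. Hence
\[
d-\beta\le3a\cdot\frac{n^2}2+a\cdot\frac{n^2}3\le11\beta,
\]
which proves the claim in this case.

Otherwise $W$ generates a subalgebra $H$ whose dimension is a proper divisor of $n^2$ larger than $n^2/3$. So $\dim H=n^2/2$, and $W^2=H$ by \eqref{eq-half}. Completing $b_1,\dots,b_{i_0}$ to a basis of $H$ by products $b_ib_j$ with $i,j\le i_0$, we find that
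\[
h:=-\deg(\cO\cap H)\le\sum_{i\le i_0}e_i+2a\Bigl(\frac{n^2}2-i_0\Bigr)\le2\beta .
\]
The bundle $\mathcal N=\cO^\vee\cap H^\perp$ is the kernel of the surjection $\cO^\vee\to(\cO\cap H)^\vee$. It has degree $d-h$, and $H^0(\mathcal N\otimes\omega_X)$ has codimension at most $h$ in $H^0(\cO^\vee\otimes\omega_X)$. Let $f$ be the largest degree of a line subbundle of $\mathcal N$. Multiplying this subbundle by $\cO\cap H$ gives an injection $(\cO\cap H)(f)\to\mathcal N$ between bundles of the same rank. Comparing degrees, we get $fn^2/2\le d$.

By the double centraliser theorem, $H$ is the centraliser of an element $\vartheta\notin F$ with $\vartheta^2\in F$. The space $H^\perp$ consists of the elements that anticommute with $\vartheta$. If $f<2$, then $\mathcal N\otimes\omega_X$ has no non-zero sections. If $f\geq2$, apply Lemma \ref{lem-freeze} to $\mathcal N\otimes\omega_X$ at a general point $t$, and diagonalise $\vartheta(t)$. The dimension of the nilpotent cone in $H^0(\mathcal N\otimes\omega_X)$ is then at most that of the cone of nilpotent matrices
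\[
\begin{pmatrix}0&\eta\\ \eta'&0\end{pmatrix},
\]
with blocks of size $s=n/2$ and entries of degree at most $f-2$. On the subspace $\eta=\eta'$, nilpotence means that $\eta$ is nilpotent. By Lemma \ref{lem-poly}, the dimension is therefore at most
\[
s^2(f-1)+\binom s2f\le\frac38n^2f\le\frac34d .
\]
Thus $\nu\le\min(d-\beta,\frac34d+2\beta)\le\frac{11}{12}d$.
\end{proof}

\section{The large field limit}\label{sec-limit}

We fix $\cO$ and $x\in Y$, and put $\theta=\nu(x)-d+n^2$. The aim of this section is the following bound.

\begin{proposition}\label{prop-limit}
For all admissible $Q$ and all $\sigma$ over $\FF_Q$ we have $w_\sigma(x)\ll Q^\theta$, with a constant independent of $Q$ and $\sigma$.
\end{proposition}

Until the last step we also fix $Q$ and $\sigma$, and work over $\FF_{Q^k}$ with $k\to\infty$. Implied constants may depend on everything except $k$. We use two kinds of $k$. By \emph{split} $k$ we mean the multiples of a sufficiently divisible integer $k_1$; for these, $A$ becomes a matrix algebra. By \emph{inert} $k$ we mean those with $k\equiv1\pmod{k_1}$; for these, $Q^k$ is admissible. In each argument $k_1$ may be enlarged finitely many times.

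\subsection{Trace functions}
Let $M$ be the stack of locally free right $\cO$-modules of rank one, modulo twists by $\cO_X(\infty)$. It is smooth of dimension $-\chi(\cO)=d-n^2$. For admissible $Q$ we have $M(\FF_Q)=Y_Q$. By Serre duality,
\[
T_x^*M=H^0(X,\cO_x^\vee\otimes\omega_X).
\]
Each quasi-compact open substack of $M$ is the quotient of a smooth variety by a general linear group. The same holds for the other stacks below. Norms of functions refer to the measure $1/|\Aut|$, so by Lang's theorem they can be computed on these varieties. Complexes are mixed, and bounded and constructible on each quasi-compact open substack. We use the theory of weights from \cite{BBD}. We write $t_\cK$ for the trace function of $\cK$ over $\FF_{Q^k}$, and $\langle j\rangle$ for $[j](j/2)$.

A \emph{basic sheaf} is a geometrically simple perverse sheaf that is pure of weight zero, defined over some finite field. We choose one in each geometric isomorphism class, defined over $\FF_Q$ if the class is stable under Frobenius. On a quasi-compact stack the following facts hold.

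\begin{enumerate}
\item[(T1)] The trace functions of finitely many distinct basic sheaves are orthonormal up to $O(Q^{-k/2})$ \cite[Theorem 1.7.2]{Ka2}.
\item[(T2)] For split $k$ we have $t_\cK=\sum_Pc_P(k)t_P$, where $P$ runs over the geometric constituents of the perverse cohomology of $\cK$. An occurrence of $P$ in degree $j$ and weight $w$ contributes a term $(-1)^j\alpha^k$ with $|\alpha|=Q^{w/2}$ to $c_P(k)$. If $\cK$ is defined over $\FF_Q$, the same formula holds for inert $k$, with $P$ restricted to the constituents defined over $\FF_Q$.
\end{enumerate}
The last assertion holds because the $k$-th power of Frobenius permutes the other constituents without fixed points. We often use the following consequence of (T2). If $P$ occurs in weight $w$, and all its occurrences in that weight lie in one degree, then $c_P(k)$ is not $o(Q^{kw/2})$ for split $k$.

\subsection{An auxiliary level}
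Let $\tM\to M$ be the torsor of trivialisations modulo $v$. Let $N$ be the upper triangular unipotent group over the residue field of $v$, regarded as a group over $\FF_q$. Let $\psi$ be the sum of the superdiagonal entries, composed with a non-trivial additive character. Let $\cW$ be the category of complexes on $\tM$ whose perverse cohomology sheaves are $(N,\psi)$-equivariant. As $N$ is connected, $\cW$ is closed under taking constituents. Open substacks of $\tM$ will always be preimages from $M$.

At a place above $v$, the trace functions of objects of $\cW$ transform by $\psi$ under the pro-unipotent Iwahori subgroup $I^+$. Let $\epsilon$ be the projector onto such vectors, and let $g=\operatorname{diag}(\varpi_v^{n-1},\dots,\varpi_v,1)$. For a spherical vector $f$ in a representation $\pi$ put $\sB f=\epsilon\pi(g)f$, and let $\sB^*$ be the adjoint map to spherical vectors.

\begin{lemma}\label{lem-whit}
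\textup{(a)} An irreducible smooth representation $\pi$ with $\epsilon\pi\ne0$ is generic.

\textup{(b)} For inert $k$ we have $\sB^*\sB=c\,\sU$, with a scalar $c=Q^{O(k)}>0$.
\end{lemma}

\begin{proof}
Extend the additive character to the local field. For (a), consider a smooth representation of the mirabolic subgroup of $\GL_j$ with a non-zero vector $f$ that transforms by $\psi$ under the part of $I^+$ in this subgroup. As in \cite{BZ}, regard $f$ as a section of a sheaf on the dual group of the unipotent radical. It is supported on the vectors congruent to $(0,\dots,0,1)$ modulo $\varpi_v$. These form one orbit of the principal congruence subgroup of $\GL_{j-1}(\fo_v)$, which fixes $f$. So $f$ has non-zero image in the stalk at $(0,\dots,0,1)$, which is the twisted Jacquet module. This image has the same property with $j-1$ in place of $j$. Induction gives a Whittaker functional.

For (b), it suffices to compute $\|\sB f_0\|^2$ for the unit spherical vector $f_0$ of a unitary unramified principal series with parameter $\alpha$. The image of $\epsilon$ is spanned by a unit vector $f_1$ supported on the open Iwahori cell. The Jacquet integral $J$ takes on $f_1$ a non-zero value whose modulus is independent of $\alpha$. The lower triangular part of $I^+$ fixes $\pi(g)f_0$, so $J(\sB f_0)=J(\pi(g)f_0)$. By the Casselman--Shalika formula \cite{CS}, this has modulus $c'|\prod_{i<j}(1-Q_v^{-k}\alpha_i/\alpha_j)|$, with $c'$ independent of $\alpha$. The constants involved are volumes, of size $Q^{O(k)}$.
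\end{proof}

For split $k$, let $L^2_\psi$ be the space of $\psi$-equivariant square-integrable functions on $\tM(\FF_{Q^k})$. By part (a) and \cite{MW}, its spectral decomposition involves only representations induced from unitary cuspidal representations of Levi subgroups of $\GL_n$. Their parameters $\tau$ are lisse Weil sheaves of rank $n$ on $X^\circ$, pure of weight zero, with Swan conductors $O_n(d)$.

\subsection{Hecke functors}
Let $\Conf_m$ be the variety of squarefree effective divisors of degree $m$ on $X^\circ$. For $1\le i\le n$, consider the stack of triples $(\Delta,E,E')$, where $\Delta\in\Conf_m$ and $E(-\Delta)\subset E'\subset E$ is a submodule of colength $i$ at each geometric point of $\Delta$. The map $f$ to $(\Delta,E)$ is smooth and projective, and the map $f'$ to $E'$ is smooth. Put
\[
\sH_{i,m}\cK=f_!f'^*\cK\langle m+mi(n-i)\rangle,\qquad\sH_i=\sH_{i,1}.
\]
We use these functors on both $M$ and $\tM$. They preserve purity of weight zero and $(N,\psi)$-equivariance. On trace functions, $\sH_{i,m}$ acts at $\Delta$ as $\pm Q^{-km/2}$ times the Hecke operator with eigenvalue $\prod_{y\mid\Delta}\tr\Lambda^i\tau(y)$.

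A lisse sheaf $\rho$ on $X^\circ$ gives a lisse sheaf $\rho^{(m)}$ on $\Conf_m$ with trace $\prod_{y\mid\Delta}\tr\rho(y)$. For $\rho$ pure of weight zero, define the geometric amplifier
\[
\sA_{\rho,m}\cK=\mathrm{pr}_{2!}\bigl((\rho^\vee)^{(m)}\otimes\sH_{1,m}\cK\bigr)\langle m\rangle .
\]
Up to a sign, which we drop, the corresponding operator on functions has as eigenvalue the coefficient of $z^m$ in
\[
Q^{-km}\prod_{y\in X^\circ}\bigl(1+\tr\tau(y)\overline{\tr\rho(y)}z^{\deg y}\bigr).
\]
Take logarithms and use \eqref{eq-RH}. For tempered $\tau$ the eigenvalue is then
\begin{equation}\label{eq-amp}
\mathrm h_m(\Omega(\tau,\rho))+O_{n,m,d}(Q^{-k/2}),
\end{equation}
where $\mathrm h_m$ is the complete symmetric polynomial. We abbreviate $\sA=\sA_{\sigma,n}$.

\begin{lemma}\label{lem-exact}
If $P\in\cW$ is basic, then $\sH_{i,m}P$ is perverse.
\end{lemma}

\begin{proof}
Let $M_0\subset\tM$ be quasi-compact and open. Over $M_0$, the trace function of $\sH_{i,m}P$ depends only on the restriction of $t_P$ to a larger such substack. Since $L^2_\psi$ is tempered, its norm on $\Conf_m\times M_0$ is bounded for split $k$. The $j$-th perverse cohomology sheaf is pure of weight $j$, so it vanishes for $j>0$ by (T1) and (T2). By the relative hard Lefschetz theorem it also vanishes for $j<0$.
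\end{proof}

Recall the geometric constituents $\sigma_1,\dots,\sigma_r$ of $\sigma$. Let $\Pi_a$ be the spectral projector of $L^2_\psi$ onto the parameters $\tau$ that geometrically contain $\sigma_a$. For basic $P\in\cW$, let $f_P$ be the restriction of $t_P$ to a quasi-compact open substack meeting its support, extended by zero. By (T1), we have $\|f_P\|\to1$, and changing the substack changes $f_P$ by $o(1)$ in norm.

\begin{lemma}\label{lem-01}
For split $k\to\infty$, the norm $\|\Pi_af_P\|$ tends to $0$ or to $1$.
\end{lemma}

\begin{proof}
The elementary symmetric polynomials $\mathrm e_j$ are polynomials with integer coefficients in the $\mathrm h_m$. So by \eqref{eq-amp} there are such polynomials $\mathsf E_j$ in the operators $\sA_{\sigma_a,m}$ that act by $\mathrm e_j(\Omega)+O(Q^{-k/2})$, where $\Omega=\Omega(\tau,\sigma_a)$. The multiset $\Omega$ consists of at most $n$ numbers of modulus one. Hence $\prod_{j=1}^n(1-|\mathrm e_j(\Omega)|^2)$ is $1$ if $\Omega$ is empty and $0$ otherwise. It follows that
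\[
\|(1-\Pi_a)f_P\|^2=\sum_{J\subset\{1,\dots,n\}}(-1)^{|J|}\Bigl\|\prod_{j\in J}\mathsf E_j\,f_P\Bigr\|^2+o(1).
\]
Each function on the right has bounded norm and is an integer combination of trace functions of complexes with quasi-compact support. By (T1) and (T2), the right side is $\sum_zn_zz^{k/k_1}+o(1)$, a finite sum over distinct $z$ of modulus one with $n_z\in\mathbb{Z}$. Its values lie in $[0,1+o(1)]$. Taking the mean square over $k$ gives $\sum n_z^2\le1$, so there is at most one term. By non-negativity, such a term equals $1$.
\end{proof}

We call a basic sheaf $P\in\cW$ \emph{good} if this limit is $1$ for every $a$.

\begin{lemma}\label{lem-good}
\textup{(a)} If $P$ is good, then $\sH_iP$ is geometrically a locally finite direct sum of sheaves $L[1]\boxtimes P'$, with $L$ lisse on $X^\circ$ and $P'$ good. All geometric constituents of $\sA P$ are good.

\textup{(b)} If a basic sheaf $P\in\cW$ is defined over $\FF_Q$ and is not good, then all constituents of $\sA P$ have negative weight.
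\end{lemma}

\begin{proof}
We work over a quasi-compact open $M_0\subset\tM$, and define $f_P$ using a sufficiently large substack. All $k$ are split.

(a) Up to $o(1)$, the function $f_P$ lies in the image of $\Pi_1\cdots\Pi_r$. The parameters $\tau$ in this image are geometrically isomorphic to $\sigma$, by comparison of ranks. For them, $y\mapsto\tr\Lambda^i\tau(y)$ is a combination of the trace functions of the geometric constituents $L$ of $\Lambda^i\sigma$. Let $h$ be the image of $f_P$ under $\sH_i$, which agrees with $t_{\sH_iP}$ over $M_0$. It follows that
\[
\Bigl\|h-\sum_Lt_{L\langle1\rangle}\otimes h_L\Bigr\|=o(1),\qquad h_L=\sum_yh(y,\cdot)\overline{t_{L\langle1\rangle}(y)}.
\]
On $M_0$, each $h_L$ is the trace function of a fixed complex. So $t_{\sH_iP}$ is within $o(1)$ of the span of the trace functions of finitely many basic sheaves $L\langle1\rangle\boxtimes P'$. By (T1), the coefficient in (T2) of any other constituent tends to zero. Since $\sH_iP$ is perverse and pure of weight zero, there is no such constituent, and $\sH_iP$ is geometrically semisimple.

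The projector $\Pi_a$ commutes with the Hecke operators, so $\|h-\Pi_ah\|=o(1)$. If $\|\Pi_af_{P'}\|\to0$, then the coefficient of $L\langle1\rangle\boxtimes P'$ tends to zero as well. Hence every $P'$ that occurs is good. Finally, the pullback of $\sH_{1,n}P$ to ordered configurations is the restriction of the $n$-fold iterate of $\sH_1$ on $P$. So $\sA P$ is geometrically a direct summand of a sum of shifts of good sheaves.

(b) The group $\operatorname{Gal}(\FF_{Q^k}/\FF_Q)$ fixes $t_P$ and permutes the $\Pi_a$ transitively. Thus $\|\Pi_af_P\|\to0$ for all $a$, and $\|\sA f_P\|\to0$ by \eqref{eq-amp}. By Lemma \ref{lem-exact} and \cite[4.2.4]{BBD}, the complex $\sA P$ lies in perverse degrees $\le0$. It also has weights $\le0$. Its constituents therefore have weight at most zero, with equality possible only in degree zero. By (T1) and (T2), equality does not occur.
\end{proof}

\subsection{Singular support}
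We use the singular support of Beilinson \cite{Be} and Saito \cite{Sai}, in the $\ell$-adic form of \cite[\S1.5--1.6]{Ba}. For a complex $\cK$ on a smooth variety $Z$, the set $\SSu(\cK)\subset T^*Z$ is closed, conical and of pure dimension $\dim Z$. It commutes with smooth pullback, and it is the union of the singular supports of the perverse constituents. We need two further properties.

\begin{enumerate}
\item[(S1)] Let $\eta$ be a function on $Z$. Its vanishing cycles on $\cK$ are supported on the set where $d\eta\in\SSu(\cK)$, and they are non-zero at every isolated point of this set. The last claim follows from the Milnor formula, the positivity of the characteristic cycle of a perverse sheaf \cite[Theorem 5.9, Proposition 5.14]{Sai}, and the exactness of vanishing cycles.
\item[(S2)] Let $\iota$ be the inclusion of a smooth subvariety of codimension $c$ whose conormal bundle meets $\SSu(\cK)$ only in the zero section. Then $\iota^*\cK\cong\iota^!\cK\langle2c\rangle$.
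\end{enumerate}

The next lemma is Sawin's observation \cite[\S1.1]{Saw}.

\begin{lemma}\label{lem-stalk}
Let $R$ be a basic sheaf on a smooth variety $Z$, and let $z$ be a rational point with $\dim(\SSu(R)\cap T_z^*Z)\le\nu\le\dim Z$. Then $|t_R(z)|^2\ll Q^{k(\nu-\dim Z)}$.
\end{lemma}

\begin{proof}
Put $c=\dim Z-\nu$. Over $\overline{\FF}_q$, a general smooth subvariety of codimension $c$ through $z$ satisfies the hypothesis of (S2) near $z$. The complex $\iota^*R[-c]\cong\iota^!R[c](c)$ lies in perverse degrees $\le0$, because $\iota$ is locally cut out by $c$ equations. So the stalk $R_z$ vanishes in degrees above $-c$, and its Frobenius eigenvalues have weight at most $-c$.
\end{proof}

\begin{lemma}\label{lem-nilp}
Let $\cK$ be a complex on $M$. Suppose that, for every $i$, all covectors in $\SSu(\sH_i\cK)$ have zero component along $X^\circ$. Then $\SSu(\cK)$ consists of nilpotent elements.
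\end{lemma}

\begin{proof}
We work over $\overline{\FF}_q$. Near $y\in X^\circ$, Morita equivalence identifies our modules with vector bundles of rank $n$, and covectors with Higgs fields. Let $(y,E,E')$ be a point of the Hecke stack, $\xi'$ a covector at $E'$, and $(\beta,\xi)$ a covector at $(y,E)$. The usual local computation (see \cite[\S20]{AGKRRV}) shows that $f'^*\xi'=f^*(\beta,\xi)$ if and only if
\[
\xi=\xi'\text{ away from }y,\qquad\beta=\pm\tr(\xi\mid E/E').
\]
Given $y$ and $E'$, the bundle $E$ corresponds to the subspace $W=E(-y)/E'(-y)$ of the fibre $E'_y$. The field $\xi'$ extends to $E$ exactly when it preserves $W$.

Suppose that $(E',\xi')\in\SSu(\cK)$ is not nilpotent. Choose $y\in X^\circ$ at which $\xi'$ has an eigenvalue $\alpha\ne0$, of multiplicity $i$, and let $W$ be the generalised eigenspace. This determines $E$ and a covector $\omega=(\beta,\xi)$. We have $\beta=\pm i\alpha\ne0$, as the characteristic exceeds $n$. We shall show that $\omega\in\SSu(\sH_i\cK)$, contrary to the hypothesis.

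Choose a smooth chart $Z$ of $X^\circ\times M$ with a point $z$ above $(y,E)$. Let $f:Z_1\to Z$ be the pullback of the Hecke stack, $z_1\in Z_1$ our point above $z$, and $\mathcal G=f'^*\cK$ on $Z_1$. Let
\[
\Gamma=\{(z',\omega')\in Z_1\times_ZT^*Z:f^*\omega'\in\SSu(\mathcal G)\}.
\]
A sum of generalised eigenspaces of an endomorphism is isolated among its invariant subspaces. Applied to $W\subset E'_y$, this shows that the stack underlying $\Gamma$ is quasi-finite over $X^\circ\times\SSu(\cK)$ at our point. So $\Gamma$ has dimension at most $\dim Z$ at $(z_1,\omega)$. Applied to $E'/E(-y)\subset E_y$, which is the sum of the generalised eigenspaces for the other eigenvalues, it shows that $(z_1,\omega)$ is isolated in its fibre over $T^*Z$.

Let $\Gamma'\subset T^*Z$ be the closure of the image of a small neighbourhood of $(z_1,\omega)$ in $\Gamma$. In \'etale coordinates at $z$, the projectivised tangent cone of $\Gamma'$ at $\omega$ has dimension less than $\dim Z$. The symmetric matrices whose graph contains a given non-zero vector form a set that is empty or has codimension $\dim Z$. So the graph of a general symmetric matrix meets this cone only in $0$. Since the characteristic is odd, there is a function $\eta$ with $d\eta(z)=\omega$ and with this matrix as its Hessian. The graph of $d\eta$ then meets $\Gamma'$ in $\omega$ as an isolated point.

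Hence $z_1$ is isolated in the set where $d(\eta\circ f)\in\SSu(\mathcal G)$. By (S1), the vanishing cycles of $\eta\circ f$ on $\mathcal G$ have a non-zero direct summand supported at $z_1$. Vanishing cycles commute with the proper map $f$. So those of $\eta$ on $f_!\mathcal G$ are non-zero at $z$, and $\omega\in\SSu(f_!\mathcal G)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-limit}}
From now on $k$ is inert. The stack with full level structure modulo $v^n$ has a map $p_1$ to $\tM$, given by reducing the level, and a map $p_2$ to $M$, given by translation by $g$. Put $\Xi=p_{2!}p_1^*$. Up to scalars $Q^{O(k)}$, the operator $\sB^*$ is induced by $\Xi$, and $\sB\delta_x$ is the trace function of a complex $\mathcal D\in\cW$. To obtain $\mathcal D$, apply $p_{1!}p_2^*$ to $x_!\overline{\mathbb{Q}}_\ell$ and average over $(N,\psi)$. It is defined over $\FF_q$ and has quasi-compact support.

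Since $v\notin X^\circ$, the functor $\Xi$ commutes with the $\sH_i$. By Lemma \ref{lem-good}(a) and Lemma \ref{lem-nilp}, the complex $\Xi P$ has nilpotent singular support whenever $P$ is good.

Fix a quasi-compact open neighbourhood $M_0=[Z/\GL_b]$ of $x$ in $M$ and a point $z\in Z(\FF_q)$ above $x$. For $j\geq1$ consider
\[
\Phi=\sU\sA^j\delta_x=c^{-1}\sB^*\sA^j\sB\delta_x .
\]
Expand $t_{\mathcal D}$ by (T2), apply $\sA$, expand again, and so on. Only a quasi-compact part of $\tM$, and so only finitely many basic sheaves, affect the values on $M_0$. By Lemma \ref{lem-good}, good sheaves produce only good sheaves, while the coefficients of the others gain a factor $O(Q^{-k/2})$ at each step. Hence on $M_0$
\begin{equation}\label{eq-decomp}
\Phi=\Phi'+O(Q^{k(C_0-j/2)}),
\end{equation}
where $\Phi'$ is a linear combination of the $t_{\Xi P}$ for $P$ in a finite set of good sheaves independent of $k$. The exponent $C_0$ accounts for the scalars, the weights of $\mathcal D$, the map $p_2$ and the dimensions of the automorphism groups over $M_0$. It is independent of $j$, $Q$ and $\sigma$.

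On $Z$, expand $\Phi'$ in the trace functions of basic sheaves. All of these have nilpotent singular support, whose fibre at $z$ has dimension at most $\nu(x)$. By (T1), Lemma \ref{lem-stalk} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-local}
|\Phi'(x)|^2\ll Q^{k(\nu(x)-\dim Z)}\sum_{z'\in Z(\FF_{Q^k})}|\Phi'(z')|^2\ll Q^{k\theta}\|\Phi'\|_{M_0}^2 .
\end{equation}

We compare this with the spectral expansion on $Y_{Q^k}$. Let $a_k(\tau)$ be the eigenvalue of $\sA$ for a tempered parameter $\tau$. It depends only on the class of $\tau$, because the central character is trivial and $\sA$ involves divisors of degree $n$. By \eqref{eq-amp} and Section \ref{sec-spectrum},
\begin{equation}\label{eq-ak}
a_k(\tau)=\mathbf 1_{\tau\sim\sigma}+O_{n,d}(Q^{-k/2}).
\end{equation}
Let $\delta_\sigma$ be the projection of $\delta_x$ to the forms with parameter $\sim\sigma$ over $\FF_{Q^k}$. Put $w=\delta_\sigma(x)=\|\delta_\sigma\|^2$. Then $\Phi$ is a scalar of size $\asymp1$ times $\delta_\sigma$, up to an error of norm $O(Q^{k(n-j)/2})$.

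Now fix $j$ large in terms of $n$, $d$ and $C_0$, so that this error and the one in \eqref{eq-decomp} are negligible, both pointwise and in norm. Then \eqref{eq-local} gives $w^2\ll Q^{k\theta}w+Q^{2k\theta}$, that is, $w\ll Q^{k\theta}$. Together with \eqref{eq-mass} and \eqref{eq-ak}, this yields
\begin{equation}\label{eq-Wk}
W_k:=\langle\sU\sA^j\delta_x,\sA^j\delta_x\rangle=\sum_\tau u(\tau)|a_k(\tau)|^{2j}w_\tau(x)\ll Q^{k\theta}.
\end{equation}

It remains to remove the dependence of the constant on $Q$ and $\sigma$. For each $\lambda$ in \eqref{eq-U}, consider the chains that start at the module $x$, descend by $j$ modifications along divisors in $\Conf_n$, make one modification of type at most $\lambda$ at $v$, ascend by $j$ modifications, and end with an isomorphism to $x$. They form a quasi-projective variety over $\FF_q$ that does not depend on $Q$ or $\sigma$. Up to a power of $Q^k$ and the factors $c_\lambda(Q_v^k)$, the number $W_k$ is a sum over the $\FF_{Q^k}$-points of these varieties. The summand is the trace function of a tensor product of $2j$ pullbacks of $\sigma^{(n)}$ and $(\sigma^\vee)^{(n)}$.

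The rank and the Swan conductors of $\sigma$ are bounded in terms of $n$ and $d$. By \cite[\S\S6--7]{SFFK}, so is its complexity, and complexity stays bounded under tensor products, direct summands, and direct and inverse images along fixed maps. Hence the compactly supported Betti numbers of these sheaves are bounded independently of $Q$ and $\sigma$. Thus, for $k\equiv1\pmod{k_0}$, the number $W_k$ is a sum of at most $B$ terms $\pm\alpha^k$, with $B$ independent of $Q$ and $\sigma$.

Lemma \ref{lem-power} and \eqref{eq-Wk} give $W_1\le BQ^\theta$. All terms of the sum in \eqref{eq-Wk} are non-negative, and $|a_1(\sigma)|\geq1/2$ by \eqref{eq-ak} once $Q$ is large in terms of $n$ and $d$. For such $Q$ we get $w_\sigma(x)\le2^{n^2+2j}BQ^\theta$. The remaining $Q$ are covered by \eqref{eq-mass}. \qed

\section{Proof of the theorems}

A normalised tempered eigenform with parameter $\sigma$ satisfies $|\phi(x)|^2\le w_\sigma(x)$. Proposition \ref{prop-limit} verifies the hypothesis of Proposition \ref{prop-transfer} with $\theta=\nu(x)-d+n^2$. This proves Theorem \ref{thm-point}.

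Inserting Proposition \ref{prop-nu}, we obtain
\[
\|\phi\|_\infty\le C_n^{d/2}q^{n^2/2}q^{-\delta d},
\]
with $\delta=1/24$ in general and $\delta=1/8$ for prime $n$. By \eqref{eq-vol}, this gives Theorem \ref{thm-all}, and Theorem \ref{thm-prime} for tempered forms. For prime $n$, the discrete automorphic representations of $\GL_n$ that are not cuspidal are characters \cite{MW}. A non-tempered eigenform is then a multiple of a character of the reduced norm, so $|\phi|=V^{-1/2}$. This completes the proof of Theorem \ref{thm-prime}. \qed

\section{Remarks on the optimal exponent}\label{sec-remarks}

At a point with $\nu(x)=0$, Theorem \ref{thm-point} gives $|\phi(x)|\ll V^{-1/2+c_n/\log q}$. A bound of this strength cannot hold at all points for all orders.

\begin{proposition}
For each $A$ there are orders with $V\to\infty$ and $L^2$-normalised tempered Hecke eigenforms $\phi$ for them such that
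\[
\|\phi\|_\infty\gg V^{-\frac14-\frac1{4(n+1)}}.
\]
\end{proposition}

\begin{proof}
Fix an order that carries a tempered eigenform, a corresponding automorphic representation $\pi$, and a place $y\notin S$. Replace $\cO_y$ by $\fo_y+\varpi_y^tM_n(\fo_y)$, so that $V\asymp q_y^{t(n^2-1)}$. The representation $\pi_y$ is an irreducible unramified principal series. The dimension of its space of invariants is therefore the number of complete flags over $\fo_y/\varpi_y^t$, which is at least $q_y^{tn(n-1)/2}$. So we obtain a Hecke eigenspace of dimension $\gg V^{n/(2n+2)}$. The diagonal of its reproducing kernel has mean value $\gg V^{n/(2n+2)-1}$. We take for $\phi$ the normalised kernel at a point where the diagonal is largest.
\end{proof}

For large primes $n$, and as $q\to\infty$, the best saving valid for all orders thus lies between $1/8$ and $1/4+o(1)$. We do not determine it. Nor do we treat small $q$, or the non-tempered forms that exist in composite degree. Both the transfer in Section \ref{sec-amp} and the sheaf theory in Section \ref{sec-limit} rely on extending the constant field, so they do not apply over $\mathbb{Q}$, where a saving independent of the degree remains open.

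\end{document}
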